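# Shellability of spheres is NP-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that deciding shellability of triangulated $d$-spheres is NP-complete for every $d\ge3$. This settles the sphere case of a 1978 question of Danaraj and Klee. More strongly, it is NP-hard to distinguish vertex decomposable $d$-spheres with $N$ faces from those on which every discrete Morse function has at least $N^{1-\varepsilon}$ critical faces. The same holds for balls. In particular, collapsibility of triangulated 3-balls is NP-complete.

## 1. Introduction

### Previous results

Danaraj and Klee [DK], in *Which spheres are shellable?*, asked how efficiently shellability can be tested. Goaoc, Paták, Patáková, Tancer and Wagner [G+] proved NP-completeness for general complexes of dimension at least two. Paták and Tancer [PT] proved it for $d$-balls, $d\ge3$. They explicitly left open the cases of spheres, closed manifolds and closed pseudomanifolds. The problem for 3-spheres is also recorded as open in [MST].

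Collapsibility is NP-complete for 3-complexes (Tancer [T]), even for those embeddable in $\mathbb R^3$ [PT]. Minimizing the number of critical faces of a Morse matching is NP-hard (Joswig and Pfetsch [JP]). For general complexes of dimension at least three, it is NP-hard to approximate within $N^{1-\varepsilon}$ (Bauer and Rathod [BR]). These results do not cover spheres or balls.

### New results

A *Morse matching* is an acyclic matching in the Hasse diagram of nonempty faces. Unmatched faces are *critical*.

**Theorem 1.** Fix $d\ge3$ and $0<\varepsilon<1$. From a graph $G$ one can construct, in deterministic polynomial time, a simplicial PL $d$-sphere $S$ with $N$ faces and a PL $d$-ball $S^-\subset S$ such that:

1. If $G$ is 3-colourable, then $S$ and $S^-$ are vertex decomposable.
2. Otherwise, every Morse matching on $S$ or on $S^-$ has at least $N^{1-\varepsilon}$ critical $(d-1)$-faces.

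**Corollary 2.** Fix $d\ge3$.

- Shellability of $d$-spheres is NP-complete.
- Collapsibility of $d$-balls is NP-complete.
- Vertex decomposability, constructibility and local constructibility are NP-hard, both for $d$-spheres and for $d$-balls.
- Deciding whether a $d$-sphere has a Morse matching with two critical faces is NP-complete. Approximating the minimum number of critical faces of a $d$-sphere within $N^{1-\varepsilon}$ is NP-hard.

*Proof.* For spheres and balls,
$$\text{vertex decomposable}\Rightarrow\text{shellable}\Rightarrow\text{constructible}\Rightarrow\text{locally constructible}.$$
A locally constructible ball, or such a sphere minus a facet, collapses to a complex of dimension at most $d-2$ [BZ]. So each of these properties gives a Morse matching without critical $(d-1)$-faces. In the other direction, shellable balls are collapsible, and shellable spheres have Morse matchings with two critical faces. All hardness claims now follow from Theorem 1. Shellings, collapses and matchings can be checked in polynomial time. ∎

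The bound $d\ge3$ is optimal, since all triangulated 2-spheres and discs are vertex decomposable [PB].

### Method

We start from the idea of Bauer, Rathod and Spreer [BRS], who build on [BLPS]. They encode a system of implications by modified dunce hats. Each gadget is unlocked either when its premises have been removed or by paying for an *axiom*.

Once such gadgets are filled in to form a sphere, the added tetrahedra can permit unintended collapses. We therefore encode the implications in the fundamental group of a link complement, which does not depend on the triangulation. Each dunce hat becomes a small cancellation relator, and axioms are paid for with meridians. We triangulate $S^3$ so that each link component has a bounded number of edges. This limits the number of axioms each component can pay for.

We make no attempt to optimize the degree of the polynomial running time.

## 2. A selection problem

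An *instance* consists of a set $R$ of *resources* and a nonempty set of *tasks*. Each task has at least two *options*. The options of one task are pairwise disjoint subsets of $R$, each of size at least two. A *selection* chooses one option for each task. The *load* of a resource is the number of tasks whose chosen option contains it.

The following is a form of the hardness of vector scheduling, due to Chekuri and Khanna [CK]. We give a direct proof in the spirit of Barto and Kozik [BK].

**Lemma 3.** Fix $h\ge1$. From a graph $G$ one can construct an instance in polynomial time such that:

- if $G$ is 3-colourable, some selection has all loads at most 1;
- otherwise, every selection has a load greater than $h$.

*Proof.* Two partial colourings *clash* if they differ at a common vertex. A *$k$-system* assigns a proper 3-colouring $f_A$ of $G[A]$ to every nonempty vertex set $A$ with $|A|\le k$. Put $k_0=1$ and $k_{i+1}=k_i+2\cdot3^{k_i}$.

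We claim that if $G$ is not 3-colourable, then every $k_i$-system has $2^i$ pairwise clashing members. This is trivial for $i=0$.

Take a $k_{i+1}$-system and a nonempty set $B$ with $|B|\le k_i$. We show that there are $A,A'\supseteq B$ such that $f_A$ and $f_{A'}$ agree on $B$ but clash. Suppose not. Then, for each $g:B\to\{1,2,3\}$, the members extending $g$ are mutually compatible. Since $G$ is not 3-colourable, some edge $e_g$ lies in none of their domains. The set $A=B\cup\bigcup_g e_g$ has size at most $k_{i+1}$. But $f_A$ extends some $g$ and its domain contains $e_g$, a contradiction.

Assign to $B$ the common restriction of these two members. This defines a $k_i$-system, which has $2^i$ pairwise clashing members. Replacing each by its two extensions proves the claim.

Fix $i$ with $2^i>h$. Create a task for each nonempty $A$ with $|A|\le k_i$, with one option for each proper 3-colouring of $G[A]$. For every set of $h+1$ pairwise clashing options of distinct tasks, create a resource belonging to exactly those options. Also give each option two private resources.

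The restrictions of a proper colouring of $G$ give loads at most 1. If there is no such colouring, the claim gives a load of $h+1$.

A task with one option has at least three, by permuting colours. If some task has none, then $G$ is not 3-colourable. In that case output instead $2h+1$ tasks, each with options $\{1,2\}$ and $\{3,4\}$. ∎

In Sections 3–5 we fix $h$ and an instance, and put $n=|R|$.

## 3. A group that encodes the implications

### 3.1 The presentation

A *sentence* is a pair $s=(j,c)$, where the resource $c$ belongs to an option of task $j$. Write $c(s)=c$. We regard the options of $j$ as sets of sentences $U_{j,1},\dots,U_{j,q}$, with the second index taken modulo $q=q(j)$. Distinct sentences of one task have distinct resources.

Let $F$ be the free product of groups of order two generated by the *letters* $m_c$, one for each resource, and $t_s$, one for each sentence. The letter $m_c$ and the letters $t_s$ with $c(s)=c$ have *type* $c$. A word is *reduced* if no two adjacent letters are equal. Put
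$$g_s=m_{c(s)}t_s,\qquad K=n\big((160hn)^2+40\big).$$

For each $s\in U_{j,i}$ and each sign, define a relator
$$r_s^\pm=g_s\,w_s^\pm,\qquad w_s^\pm=g_{u_1}^{2a_1}g_{u_2}^{2a_2}\cdots g_{u_K}^{2a_K},\tag{1}$$
where $u_1,u_2,\dots$ runs cyclically through $U_{j,i\pm1}$. We call $g_s$ the *head*, $g_u^{2a}$ a *$u$-block*, and $U_{j,i\pm1}$ the *premise* of the relator. The head plays the role of the free edge of a modified dunce hat.

If there are $T$ blocks in all the relators together, choose the exponents $a$ to be $T+1,\dots,2T$, each used once. With $\ell=4T$, the blocks then have distinct lengths in $(\ell,2\ell]$.

For a set $J$ of tasks, let $\Gamma_J$ be the group generated by the involutions $m_c$, for all $c$, and $t_s$, for the sentences of tasks in $J$, subject to the relators of those tasks. Let $\Gamma$ be this group when $J$ contains all tasks. Its presentation has polynomial size.

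Substituting $t_s\mapsto m_{c(s)}$ for all sentences of a task $j$ sends their $g_s$ to 1. It therefore defines a surjection
$$\Gamma_J\longrightarrow\Gamma_{J\setminus\{j\}}.\tag{2}$$
In particular, $\Gamma_J$ maps onto a free product of $n\ge4$ groups of order two, so it is not cyclic.

Cyclically consecutive factors of a relator (head or blocks) use disjoint pairs of letters. Hence the maximal two-letter alternating subwords of length at least three are exactly the blocks.

Any subword of length $5\ell$ contains a whole block with one further letter on each side. The length of this block identifies it, and its first letter identifies the reading direction. Thus:

**(∗)** A word of length $5\ell$ has at most one occurrence among all the cyclic relators and their inverses.

We use Greendlinger's lemma for free products [LS, Theorem V.9.3], in the following form. Let $\mathcal R$ be a set of cyclically reduced words in a free product of groups of order two, closed under inversion and cyclic permutation, and let $\lambda\le1/6$. Suppose each $r\in\mathcal R$ has $|r|>1/\lambda$, and its common prefix with any other member is shorter than $\lambda|r|$. Then every nonempty reduced word in the normal closure of $\mathcal R$ contains a subword of some $r\in\mathcal R$ of length greater than $(1-3\lambda)|r|$.

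Our relators satisfy $K\ell<|r|\le2K\ell+2$. By (∗), the lemma applies to each $\Gamma_J$ with $\lambda=5/K$, and
$$3\lambda|r|+1\le31\ell.\tag{3}$$

### 3.2 From generators to selections

**Proposition 4.** Suppose $\Gamma$ is generated by at most $a$ conjugates of $m_c$ for each $c$, together with at most $e$ further elements, where $a+e\le h$. Then some selection has all loads at most $h$.

The proof adapts Stallings folding and the graph minimization method of Arzhantseva and Ol'shanskii [AO].

A *labelled graph* is a finite connected graph, with loops and parallel edges allowed, whose edges are labelled by letters. Since letters are involutions, edges are unoriented. We do not distinguish the two directions around a loop, but a loop contributes 2 to the degree.

A labelled graph is *folded* if distinct edges at a vertex have distinct labels. It *carries* $\Gamma_J$ if the labels of closed walks at some vertex, equivalently at every vertex, represent all elements of $\Gamma_J$.

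For a labelled graph $\Theta$, let $\nu_c(\Theta)$ be its cycle rank after deleting all loops whose labels are not of type $c$. The cycle rank of $\Theta$ itself is at most $\sum_c\nu_c(\Theta)$.

**Lemma 5.** Let $J\ne\emptyset$, and let $\Theta_0$ carry $\Gamma_J$, with all $\nu_c(\Theta_0)\le h$. Then there are a folded graph $\Theta$ carrying $\Gamma_J$ and an option $U$ of a task in $J$ such that:

- $\nu_c(\Theta)\le\nu_c(\Theta_0)$ for all $c$;
- for every $u\in U$, some positive power of the word $g_u$ labels a closed walk in $\Theta$.

*Proof.* Among the graphs that carry $\Gamma_J$ and satisfy the first condition, choose $\Theta$ with the fewest edges.

*Step 1: the shape of $\Theta$.* Suppose distinct edges $vv'$ and $vv''$ have the same label. Identify them, identifying $v'$ with $v''$. The result still carries $\Gamma_J$. If $v'=v''$, this deletes a duplicate edge. Otherwise it preserves the cycle rank and loses no loop. In neither case does any $\nu_c$ increase. So $\Theta$ is folded, by minimality. Similarly, it has no vertex of degree one.

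Its cycle rank $\rho$ satisfies $2\le\rho\le hn$, since $\Gamma_J$ is not cyclic. The vertices of degree at least three, called *nodes*, therefore divide $\Theta$ into at most $3\rho-3$ arcs.

*Step 2: reading most of a relator.* If some vertex has a loop for every letter of $\Gamma_J$, any option works. Otherwise choose a vertex and a letter $x$ with no $x$-loop at that vertex. A closed walk there has label $y$ equal to $x$ in $\Gamma_J$. As $\Theta$ is folded, we may take $y$ reduced. The word $y$ is not $x$.

Apply Greendlinger's lemma to the reduced form of $yx$, and discard the last letter of the subword obtained. What remains is a subword of $y$. By (3), after reversing direction if necessary, some walk $p$ in $\Theta$ reads all of a cyclic relator $r$ except a nonempty word of length at most $31\ell$. Let $U$ be the premise of $r$.

Cut $p$ at its visits to nodes, and call the resulting parts *runs*. The walk never uses an edge twice in succession. So each run lies in one arc, and each run other than the first and last traverses a whole arc.

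*Step 3: every run is shorter than $50\ell$.* Suppose some run is not. Remove its first and last $5\ell$ edges, leaving a path $\alpha$ of length at least $40\ell$.

No other run uses an edge of $\alpha$. Indeed, such a run would have an end at a node, so it would also traverse one of the two removed portions. This contradicts (∗). Hence $p$ traverses $\alpha$ exactly once, and neither end of $p$ is interior to $\alpha$.

Attach a new path from the end of $p$ to its start, spelling the missing part of $r$. This adds at most $31\ell$ edges and raises each $\nu_c$ by at most one. We now have a closed walk that traverses $\alpha$ once and has trivial label in $\Gamma_J$. So any traversal of $\alpha$ can be rerouted along the rest of this walk.

Delete the edges and interior vertices of $\alpha$. The graph remains connected and carries $\Gamma_J$, and each $\nu_c$ drops by one. It has fewer edges than $\Theta$, a contradiction.

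*Step 4: counting blocks.* A *joint* is an interior position of $p$ between two consecutive factors of $r$. Let $Y$ be the set of vertices at which joints occur. By Step 3, a run has at most 51 joints in its interior.

An interior position of a run is a joint exactly when its two adjacent labels do not form a pair $\{m_{c(u)},t_u\}$. Thus all runs traversing the same whole arc have their interior joints at the same vertices. Counting also the endpoints of runs, and the first and last runs, we obtain
$$|Y|\le53(3\rho-1)\le160hn.$$

Fix $u\in U$. Since $|U|\le n$, the relator has at least $(160hn)^2+40$ $u$-blocks. At most 33 blocks meet or abut its missing part. Therefore $p$ reads more than $|Y|^2$ $u$-blocks that start and end in $Y$.

Two of these have the same initial vertex and the same terminal vertex. Their lengths differ. Since $\Theta$ is folded, the shorter walk is an initial part of the longer. The remainder is a closed walk labelled by a positive power of $g_u$. ∎

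*Proof of Proposition 4.* We prove the following by induction on $|J|$. If $\Theta_0$ carries $\Gamma_J$ and all $\nu_c(\Theta_0)\le h$, then the tasks in $J$ have a selection in which each $c$ has load at most $\nu_c(\Theta_0)$. This is trivial for $J=\emptyset$.

Otherwise take $\Theta$ and $U$ from Lemma 5, and let $j$ be the task of $U$. For $u\in U$, let $C_u$ be the subgraph traced by the corresponding closed walk. Each vertex of $C_u$ meets exactly one edge labelled $m_{c(u)}$ and one labelled $t_u$. So $C_u$ is either an even cycle or a path with a loop at each end (possibly a single vertex with two loops). The subgraphs $C_u$ are edge-disjoint, since their types differ.

Apply the substitution (2) to the labels. The graph now carries $\Gamma_{J\setminus\{j\}}$, and every edge of $C_u$ is labelled $m_{c(u)}$. From each $C_u$ delete one edge, choosing a loop if there is one.

The ends of the deleted edge are still joined by a walk of odd length in $C_u$, whose label equals $m_{c(u)}$. So the graph still carries $\Gamma_{J\setminus\{j\}}$. No $\nu_c$ has increased, and $\nu_{c(u)}$ has dropped for every $u\in U$. Select $U$ for task $j$ and apply induction.

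Finally, build $\Theta_0$ from the given generators. At a base vertex, attach a path ending in an $m_c$-loop for each conjugate of $m_c$, and a cycle for each further nontrivial generator. This graph carries $\Gamma$, and all $\nu_c\le a+e\le h$. ∎

## 4. A link that realizes the group

An *edge* of a link diagram is a portion between consecutive crossings, or a whole component without crossings. Starting from some marked edges, called *seeds*, we spread marks by two rules:

- A mark passes through a crossing along the overstrand.
- A mark passes through a crossing along the understrand if the overstrand is marked there.

This is the process that defines the Wirtinger number [BKVV]. If all top ends of a braid are marked, the whole braid becomes marked.

**Proposition 6.** In polynomial time one can construct a diagram $D$ of a link $L$, with four components for each resource and a *base edge* on each component, such that:

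1. There is a surjection $\pi_1(S^3\setminus L)\to\Gamma$ taking each meridian of a component of resource $c$ to a conjugate of $m_c$.
2. If some selection has all loads at most 1, then all of $D$ can be marked from the base edges and at most one further seed on each component.

*Proof.* We label the arcs of $D$ by involutions of $\Gamma$, so that passing under an arc labelled $y$ changes the label $x$ to $yxy$. By the Wirtinger presentation, such a labelling defines a homomorphism.

*Bands.* A *band* is a pair of adjacent parallel strands with the same label. Passing under a band does not change a label. Consider adjacent bands labelled $x$ and $y$.

- Passing the first over the second swaps them and preserves both labels.
- Passing the first over one strand of the second and under the other swaps them, changes $x$ to $yxy$, and preserves $y$.

Combining these moves, we can conjugate the label of one band by any word in the labels of the other bands. The resulting braid returns every strand to its position and preserves all other labels. Its size is polynomial in the word length and the number of bands.

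Put $b_s=t_sm_{c(s)}t_s$. In $\Gamma$ we have $w_s^\pm=t_sm_{c(s)}$. Hence
$$g_s^2=m_{c(s)}b_s,\qquad w_s^\pm\,m_{c(s)}\,(w_s^\pm)^{-1}=b_s.\tag{4}$$

For each resource $c$, start with two vertical bands labelled $m_c$: a *reference band* and a *working band*. We stack one tangle for each task. Each tangle restores the positions and labels of all strands.

*The tangle of a task.* Let the options be $U_1,\dots,U_q$, with $U_0=U_q$. *Cable $i$* consists of the bands of the resources of $U_i$. Use swaps to put these cables in columns $1,\dots,q$, to the right of all other bands. Leave room for a column 0 immediately to the left of column 1.

Place braid boxes $1,\dots,q$ at successively lower heights, with box $i$ acting on columns $i-1$ and $i$. Below box $q$, lead cable $q$ up the right side. Then lead it leftwards above all the boxes, passing *under* columns $q,\dots,1$, and down into column 0. This return path changes no labels. For $q=3$ the picture is as follows, where each line is a cable.

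```
            1   2   3
            |   |   |
        +---|---|---|---+
        |   |   |   |   |
       [box 1]  |   |   |
        |   |   |   |   |
        |  [box 2]  |   |
        |   |   |   |   |
        |   |  [box 3]  |
        |   |   |   |   |
        |   |   |   +---+
        3   1   2
```

Cable $i$ passes first through box $i$ and then through box $i+1$, with indices modulo $q$. Between these two boxes, label the working band of $s\in U_i$ by $b_s$. Everywhere else outside the boxes, the bands of resource $c$ have label $m_c$.

Box $i$ realizes these labels in two stages.

1. It conjugates the working band of each $s\in U_i$ by $w_s^-$. By (1) and (4), this is a word in the labels of column $i-1$, and the new label is $b_s$.
2. It conjugates the working band of each $u\in U_{i-1}$ by $(w_u^+)^{-1}$. This is a word in the new labels of column $i$, and it restores the label $m_{c(u)}$.

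Finish the tangle by swapping all bands back to their original positions.

Close the stack of tangles as one closes a braid. Each of the $4n$ strands becomes one component. Its base edge is the edge containing its closing arc.

The image of the homomorphism contains all $m_c$ and $b_s$. By (4) it contains all $g_s^2$, hence by (1) all $g_s$, and hence all $t_s$. This proves statement 1.

*Marking.* If option $i$ is selected for a task, put a seed on each strand of cable $i$ just below box $i$. Since loads are at most 1, each component gets at most one such seed.

Suppose the top ends of the task's tangle are marked. Marks reach the top of each box $k$ in column $k$, because these strands pass over the return path. For the same reason, marks can travel along the whole return path once they reach it.

The seeds supply the other input of box $i+1$. So the boxes $i+1,i+2,\dots,i$ become marked in cyclic order, and then the whole tangle is marked. Processing the tangles from top to bottom proves statement 2. ∎

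## 5. A triangulation in which every component is short

Consider two moves on a subgraph of a simplicial complex:

- **(a)** Add an edge with exactly one endpoint already present, together with its other endpoint.
- **(b)** Add the third edge of a triangle whose other two edges are present.

The complex *grows from* a subgraph if these moves can produce its entire 1-skeleton.

**Lemma 7.** If a triangulated 3-sphere grows from a vertex, then removing any one tetrahedron leaves a collapsible complex.

*Proof.* Let $Y$ consist of the 1-skeleton and the triangles used in moves (b). Reversing the moves collapses $Y$ to a vertex. By Alexander duality, $S^3\setminus Y$ is connected. By Euler characteristic, the number of triangles outside $Y$ is one less than the number of tetrahedra. These triangles therefore form a spanning tree of the dual graph. Starting at the removed tetrahedron, collapse along this tree onto $Y$. ∎

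**Proposition 8.** In polynomial time one can construct a triangulation $T_0$ of $S^3$ and a tetrahedron $\tau$ of it such that:

1. $L$ is a subcomplex disjoint from $\tau$, and each component of $L$ has four edges.
2. If some selection has all loads at most 1, then $T_0$ grows from the edges of $\tau$.

*Proof.* *Construction.* Redraw $D$ using axis-parallel segments with corners in $4\mathbb Z^2$. By rotating crossings where necessary, arrange that every overstrand is parallel to the $x$-axis. This can be done in a grid of polynomial size.

Let $Q$ be a rectangle containing $D$ with a margin of at least two, tiled by unit squares centred at integer points. Divide $Q\times[0,3]$ into unit cubes. Realize $L$ by lifting the $x$-parallel segments to height $5/2$ and the $y$-parallel segments to height $1/2$, and joining them vertically at corners.

Each component passes through a cyclic chain of cubes. On its base edge choose a *base cube*, whose centre projects to a point at distance 2 from $4\mathbb Z^2$. The union of the other cubes in the chain is the component's *corridor*.

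Each cube of a corridor meets the union of the preceding ones in exactly one square. So the corridor is a 3-ball, and it meets $L$ in an unknotted spanning arc. Make each corridor a single 3-cell by deleting the open squares between its consecutive cubes. All grid edges of these cubes remain on its boundary.

Add the outside of the box as one more 3-cell. We obtain a regular cell decomposition $X$ of $S^3$. Let $T_0$ be its barycentric subdivision.

The arc in a corridor is unknotted, so we may take it to consist of two radii from the corridor's centre. Each component of $L$ is then a 4-cycle. Its vertices are the centres of its corridor, of its base cube, and of the two squares between them.

Choose $\tau$ in the outer cell, with a triangle in a corner square of the top face $Q\times\{3\}$. This proves statement 1.

*Moves on grid edges.* Call a grid edge present when both its halves are. Moves (a) and (b) allow the following operations.

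- **(A)** Add a grid edge with exactly one endpoint present.
- **(B)** Add the fourth side of a square of $X$ whose other three sides are present.
- **(C)** Once for each corridor or base cube, do the same for any grid square, deleted or not, whose four sides lie on the boundary of that cell.

Operation (A) is two moves (a). For (B) and (C), use the centre of the square or of the 3-cell, respectively, which has not been used before. Join it to the three present sides by one move (a) followed by moves (b). Join it to the midpoint of the fourth side by (a). Then add the two halves of that side by (b).

From the edges of $\tau$ we obtain the rest of the subdivided corner square, adding spokes by (a) and boundary edges by (b). Operations (A) and (B) give all grid edges of the top face. Operation (A) then gives all vertical grid edges.

For an edge $e$ of $Q$, write $e_z=e\times\{z\}$. Call $e$ *done* if $e_0,\dots,e_3$ are all present. Applying (B) to the vertical squares over $e$ gives three cases.

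- If $D$ does not cross $e$, then $e$ becomes done.
- If a $y$-parallel segment crosses $e$, we obtain $e_2$ and $e_1$. Only $e_0$ is missing.
- If an $x$-parallel segment crosses $e$, then any one of $e_0,e_1,e_2$ yields the other two.

*Simulating the marking.* Take the seeds from Proposition 6. For each seed choose an edge $e$ of $Q$ that it crosses. The square over $e$ pierced by $L$ has its top and vertical sides present. So operation (C) lets us make $e$ done. For the base edge we choose this square on the base cube and use that cell. For the further seed we use the corridor.

Now let $\phi$ be a square of $Q$ met by $D$.

If $\phi$ contains no crossing, then $D$ crosses exactly two of its sides. When one is done, (B) on $\phi\times\{0\}$ lets us make the other done.

If $\phi$ contains a crossing, then $\phi\times\{2\}$ is a square of $X$, and its two sides above the understrand are present. So when one side of $\phi$ crossed by the overstrand is done, the other can be made done. Once both are done, (B) on $\phi\times\{0\}$ does the same for the two sides crossed by the understrand.

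These are exactly the marking rules. Hence all grid edges can be added.

Finally, add the missing edges at centres of squares, and then those at centres of 3-cells. Each subdivided cell is a cone over a connected boundary. So at most one move (a), followed by moves (b), suffices for each cell. ∎

## 6. From Morse matchings to meridians

The next lemma is a local version of an argument of Lickorish [L] and of Benedetti and Ziegler [BZ]. We need to keep track of the conjugacy classes of the generators.

For an interior $(d-2)$-face $\sigma$ of a PL $d$-ball, let $\mu_\sigma$ be the cycle in the dual graph that surrounds $\sigma$.

**Lemma 9.** Let $C$ be a PL $d$-ball that is a subcomplex of a triangulated $d$-manifold $W$, possibly with boundary. Let $\Lambda\subset C$ be a $(d-2)$-dimensional subcomplex, and let $b$ be the number of $(d-2)$-faces of $\partial C$.

Suppose a Morse matching on $W$ has no critical $(d-1)$-face interior to $C$. Then $\pi_1(\operatorname{int}C\setminus\Lambda)$ is generated by at most one conjugate of $\mu_\sigma$ for each $(d-2)$-face $\sigma$ of $\Lambda$ interior to $C$, together with at most $b+1$ further elements.

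*Proof.* Let $H$ be the dual graph of $C$. The complement of the $(d-2)$-skeleton in $\operatorname{int}C$ deformation retracts onto $H$. By general position, $\pi_1(H)\to\pi_1(\operatorname{int}C\setminus\Lambda)$ is onto.

List the matched pairs $(\sigma_i,\eta_i)$, $1\le i\le k$, in which $\sigma_i$ is an interior $(d-2)$-face of $C$ and $\eta_i$ is a $(d-1)$-face. By acyclicity, we can order them so that $\sigma_i\subset\eta_j$ implies $j\le i$.

Let $H_i$ be $H$ without the edges dual to $\eta_{i+1},\dots,\eta_k$. The cycle $\mu_{\sigma_i}$ lies in $H_i$ and uses the edge dual to $\eta_i$ exactly once. By downward induction, every $H_i$ is connected. Moreover, $\pi_1(H_i)$ is generated by $\pi_1(H_{i-1})$ and one conjugate of $\mu_{\sigma_i}$. If $\sigma_i\notin\Lambda$, this loop bounds a dual disc in $\operatorname{int}C\setminus\Lambda$, so it can be omitted.

Each edge of $H_0$ is dual to a face matched either with a $d$-face of $C$ or with a $(d-2)$-face of $\partial C$. Thus $|E(H_0)|\le|V(H_0)|+b$, and $\pi_1(H_0)$ has rank at most $b+1$. ∎

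## 7. Proof of Theorem 1

We use two published facts. Here $\operatorname{sd}$ denotes barycentric subdivision.

- **Magnard, Skotnica and Tancer [MST].** Let $Y$ be a pure complex. Suppose the link of every non-maximal face, including the empty face, becomes collapsible after removing some facets (possibly none). Then $\operatorname{sd}^2Y$ is vertex decomposable.
- **Provan and Billera [PB].** Joins of vertex decomposable complexes are vertex decomposable.

**Construction.** Let $Z$ be the boundary of a $(d-3)$-simplex, so that $Z=\{\emptyset\}$ when $d=3$. It is vertex decomposable and has $d-2$ facets. Let $b$ be the number of $(d-2)$-faces of $(\operatorname{sd}^2\partial\Delta^3)*Z$, and put
$$h=64(d-2)+b+1.$$
This constant depends only on $d$.

Apply Lemma 3 to $G$ with this $h$. Construct $\Gamma$, $L$, $T_0$ and $\tau$ as above. Let $B_0$ be the 3-ball obtained by removing $\tau$ from $T_0$. It contains $L$ in its interior.

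For an integer $M\ge3$, let $P$ be the join of an $M$-cycle and a 3-cycle. This is a 3-sphere with $3M$ tetrahedra. Replace $M$ of them by copies of $B_0$, glued along $\partial\tau$. The result is a simplicial 3-sphere $S_1$. Removing one of the unreplaced tetrahedra gives a 3-ball $S_1^-$. Set
$$S=(\operatorname{sd}^2S_1)*Z,\qquad S^-=(\operatorname{sd}^2S_1^-)*Z.$$

The number $N$ of faces of $S$ is at most $M\kappa$, where the integer $\kappa\ge3$ is a constant multiple of the number of faces of $B_0$. Choose $M=\kappa^{\lceil1/\varepsilon\rceil}$. The construction takes polynomial time, and
$$N^{1-\varepsilon}\le M^{(1+\varepsilon)(1-\varepsilon)}\le M.$$

**Suppose $G$ is 3-colourable.** Then some selection has all loads at most 1.

The sphere $P$ grows from a vertex of its 3-cycle. Add all edges at that vertex by (a), then the edges of its link by (b), and finally the opposite edge of the 3-cycle by (b).

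All triangles of $P$ survive in $S_1$. By Proposition 8, growth continues through every copy of $B_0$. So $S_1$ grows from a vertex, and $S_1^-$ is collapsible by Lemma 7.

Links of nonempty non-maximal faces in $S_1$ and $S_1^-$ are spheres or balls of dimension at most two. Each becomes collapsible after removing at most one facet. The two facts above now show that $S$ and $S^-$ are vertex decomposable.

**Suppose $G$ is not 3-colourable.** Both $S$ and $S^-$ contain $M$ copies of the $d$-ball $C=(\operatorname{sd}^2B_0)*Z$, with disjoint interiors. Suppose a Morse matching on either complex has fewer than $M$ critical $(d-1)$-faces. Then some copy of $C$ has none in its interior.

Apply Lemma 9 to this copy, with $\Lambda=(\operatorname{sd}^2L)*Z$. The boundary of $C$ has $b$ faces of dimension $d-2$, and
$$\operatorname{int}C\setminus\Lambda\;\cong\;(\operatorname{int}B_0\setminus L)\times\mathbb R^{d-3}.$$
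The fundamental group of this space is $\pi_1(S^3\setminus L)$.

A $(d-2)$-face $\sigma$ of $\Lambda$ is the join of an edge of $\operatorname{sd}^2L$ with a facet of $Z$. The loop $\mu_\sigma$ is a meridian of the component containing that edge. Each resource has four components, and each component has 16 edges in $\operatorname{sd}^2L$.

So the link group is generated by at most $64(d-2)$ meridians for each resource, together with at most $b+1$ further elements. By Proposition 6, $\Gamma$ is generated by at most $64(d-2)$ conjugates of each $m_c$ and at most $b+1$ further elements. Proposition 4 then gives a selection with all loads at most $h$, contradicting Lemma 3.

Hence every Morse matching on $S$ or $S^-$ has at least $M\ge N^{1-\varepsilon}$ critical $(d-1)$-faces. ∎
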